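# Knotted surfaces and exotic elliptic surfaces of minimal complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a connected surface in $S^4$ with one minimum and one maximum need not be smoothly unknotted. In every nonorientable genus $h\ge10$ there are infinitely many counterexamples, and they even admit $(h+1;1,1,1)$-bridge trisections. The proof gives infinitely many exotic copies of $\mathbb{CP}^2\#9\overline{\mathbb{CP}}{}^2$ with $(10,0)$-trisections. The same method shows that the Dolgachev surface $E(1)_{10,11}$ needs no 1-handles, which answers a question of Tange.

## 1. Introduction

Everything is smooth unless stated otherwise. We write $E(n)_K$ for knot surgery on the elliptic surface $E(n)$ [FS], and $b(K)$ for the bridge number of $K$. We write $E(n)_{p,q}$ for the result of logarithmic transformations of coprime multiplicities $p,q\ge2$.

### The main problem

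*Must a closed connected surface in $S^4$ whose height function has only one minimum and one maximum be unknotted?*

The answer is yes for spheres, and for projective planes by Bleiler and Scharlemann [BlS]. The case of the torus is Problem 4.30 in Kirby's list [Ki].

A stronger hypothesis is that the surface admits a $(b;1,1,1)$-bridge trisection, that is, one with a single disc in each sector. Meier and Zupan [MZ] showed that such a surface has cyclic knot group, and that surfaces with $b\le3$ are unknotted. Knotted nonorientable surfaces with cyclic group were found by Finashin, Kreck and Viro [FKV]. To my knowledge, no knotted surface was known to satisfy either hypothesis.

**Theorem A.** *For every $h\ge10$ there are infinitely many pairwise smoothly inequivalent surfaces $F\cong\#_h\mathbb{RP}^2$ in $S^4$ that are topologically unknotted, are smoothly knotted, and admit $(h+1;1,1,1)$-bridge trisections. Each is isotopic to a surface with one minimum, $h$ saddles and one maximum.*

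### Trisections

A $(g,0)$-trisection decomposes a closed 4-manifold into three balls that meet pairwise in genus $g$ handlebodies [GK]. Then $g=b_2$, the least possible trisection genus.

Lambert-Cole and Meier [LM] found infinitely many exotic *pairs* with equal trisection genus. Baykur and Saeki [BS, §7.2] asked for the smallest genus that carries an *infinite* exotic family. They obtained such a family, of type $(34,8)$, from Lefschetz fibrations on $E(1)_K$.

**Theorem B.**

1. *If $b(K)\le3n$, then $E(n)_K$ has a $(12n-2,0)$-trisection. So does $E(n)_{p,q}$ if $\min(p,q)\le3$.*
2. *If $b(K)\le4n$, then $E(n)_K$ has a handle decomposition without 1- and 3-handles.*

In particular, the Dolgachev surfaces $E(1)_{2,q}$ form an infinite exotic family of trisection genus exactly 10.

Part 2 was known for Akbulut's family [A2], for $(2,2k+1)$-torus knots [MY], and for fibered two-bridge knots and Stallings knots [LY]. Tange [T] removed the 1-handles alone when $b(K)\le9n$.

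### Elliptic surfaces

Gompf [G] suggested that $E(n)_{p,q}$ always needs a 1- or 3-handle. This fails for $E(1)_{2,3}$ [A1] and for $E(1)_{2,q}$ [MY]. I know of no earlier counterexample with $n\ge2$.

Following Yasui [Y] and Kusuda [Ku], Tange [T] removed the 1-handles when $\min(p,q)\le4$, and when $n=1$ and $\min(p,q)\le9$. He asked whether $E(1)_{10,11}$ has a handle decomposition without 1-handles [T, Question 1.5]. It does.

**Theorem C.** *Let $p<q$.*

1. *$E(n)_{p,q}$ has a handle decomposition without 1-handles if $p\le10$, or if $n\ge2$ and $p\le12$.*
2. *It has one without 1- and 3-handles if $p\le5$, or if $n\ge2$ and $p\le6$.*

### Method and scope

The starting point is the idea used by Lee and Yun [LY], which also appears in [B, MY]. One cuts the base of a Lefschetz fibration in two and cancels the 1-handles of each half against its own vanishing cycles.

We apply this to a torus fibration on only part of the manifold, whose fiber is the boundary of a 3-manifold. No knot then needs to be fibered, and every cancellation is visibly geometric. As in [T], meridional vanishing cycles cancel the 1-handles of a bridge presentation. A third set of these cycles produces a trisection, and for two-bridge knots the trisection is hyperelliptic.

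We do not settle the main problem for orientable surfaces or for $2\le h\le9$. The case of general $(p,q)$ also remains open.

## 2. Cutting into two halves

Let $M$ be the complement of an open neighborhood of a regular fiber of $E(1)$. We use three standard facts, due respectively to Kas and Moishezon, to Matsumoto, and to Gompf; see [GS, Chapter 8].

* **(F1)** A genus one Lefschetz fibration over the disc with twelve essential vanishing cycles and trivial boundary monodromy has total space $M$.
* **(F2)** Every orientation-preserving diffeomorphism of $\partial M=T^3$ extends over $M$.
* **(F3)** The result of logarithmic transformations on regular fibers of $E(n)$ depends, up to diffeomorphism, only on the multiplicities.

Let $Y$ be a compact connected oriented 3-manifold whose boundary $T=T_1\sqcup\dots\sqcup T_n$ consists of $n\ge1$ tori. Let $X(Y)$ be the closed oriented manifold obtained by gluing a copy of $M$ to each boundary component of $Y\times S^1$. By (F2), the gluing maps do not matter. For link exteriors this is the link surgery of [FS].

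**Lemma 2.1.** *If $Y$ is Seifert fibered over an $n$-holed sphere with two exceptional fibers, of orders $p$ and $q$, then $X(Y)\cong E(n)_{p,q}$.*

*Proof.* Remove neighborhoods of the exceptional fibers from $Y$. The product of what remains with $S^1$ is $T^2$ times a planar surface. Gluing in the copies of $M$ fiberwise gives $E(n)$ minus two fiber neighborhoods. Restoring the removed pieces performs logarithmic transformations of multiplicities $p$ and $q$. Apply (F3). ∎

A *word* $w$ is a finite sequence $c_1,\dots,c_N$ of essential simple closed curves in $T$. Its *monodromy* is the product of the corresponding right-handed Dehn twists. If curves $a,b$ on a torus meet once, then in $SL_2(\mathbb Z)$

$$(t_a^2t_b)^2=-1,\qquad (t_a^3t_b)^3=1. \tag{1}$$

Let $I=[0,1]$ and choose levels $0<\theta_1<\dots<\theta_N<1$. Define $Z(w)$ by attaching 2-handles to $Y\times I$ along the curves $c_k\times\{\theta_k\}$, with framing one less than the surface framing. Then

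$$\partial Z(w)=(Y\times0)\cup C(w)\cup(Y\times1).$$

Here $C(w)$ is the $T$-bundle over $I$ obtained by cutting $T\times I$ at the levels $\theta_k$ and regluing by the Dehn twists. The vertical lines of $T\times I$ continue across the cuts.

Suppose that $ww'$ has trivial monodromy. Define a diffeomorphism $\psi:\partial Z(w')\to\partial Z(w)$ as follows.

* It sends $Y\times i$ to $Y\times(1-i)$ by the identity.
* It sends $C(w')$ to $C(w)$ by a bundle map reversing $I$.
* This bundle map preserves vertical lines except over a short interval $J$ at the top of $C(w)$. There we insert an isotopy from the total monodromy to the identity.

We arrange that the levels of $w'$ land above those of $w$ and below $J$.

**Lemma 2.2.** *If $ww'$ has trivial monodromy and twelve curves on each $T_j$, then $X(Y)\cong Z(w)\cup_\psi Z(w')$, for any choice of the isotopy.*

*Proof.* By the handle description of Lefschetz fibrations [GS, §8.2], $Z(w)$ is the union of $Y\times I$ and a Lefschetz fibration with fiber $T$ over a half-disc. The part over the semicircle is glued to $T\times I$, and the part over the diameter is $C(w)$.

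The map $\psi$ joins the two copies of $Y\times I$ into $Y\times S^1$. It joins the two fibrations into one over a disc, with vanishing cycles $ww'$. Apply (F1) and (F2). ∎

Call a 4-manifold a *trace* if it is obtained from $B^4$ by attaching 2-handles. Every $Z(w')$ has a decomposition with handles of index at most 2. Turning it upside down gives the following.

**Corollary 2.3.** *In Lemma 2.2, if $Z(w)$ is a trace, then $X(Y)$ needs no 1-handles. If $Z(w')$ is also a trace, then $X(Y)$ has a decomposition without 1- and 3-handles.*

## 3. Proof of Theorem C

Choose integers $r,r'$ coprime to $p$, and integers $\varepsilon_{jk}$ for $1\le j\le n$ and $1\le k\le p$, such that

$$qr'\equiv\pm1\pmod p,\qquad \sum_{j=1}^n\sum_{i=1}^k\varepsilon_{ji}=\Big\lfloor\frac{kr'}p\Big\rfloor-\Big\lfloor\frac{kr}p\Big\rfloor\quad(1\le k\le p). \tag{2}$$

Choose $s$ with $ps-qr'=\pm1$.

Let $U$ and $U'$ be solid tori with boundary $T_0=\mathbb R^2/\mathbb Z^2$ and with meridians $(p,r)$ and $(q,s)$ respectively. Write $(x,y)$ for the coordinates on $T_0$. Choose disjoint closed intervals $L_1,\dots,L_n\subset(0,\frac12)$ and put $A_j=L_j\times S^1$.

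Let $Y$ be obtained by gluing $U$ to $U'$ along the complement of the interiors of the $A_j$. Its boundary torus $T_j$ consists of the two copies of $A_j$. The $y$-circles extend to a Seifert fibration, so $X(Y)\cong E(n)_{p,q}$ by Lemma 2.1.

Let $D$ be a meridian disc of $U$ with boundary

$$\gamma=\{(x,rx/p):-p/2\le x\le p/2\}.$$

The curve $\gamma$ crosses $A_j$ in $p$ arcs. For each $k=1,\dots,p$, exactly one of these arcs lies in the range $(k-1)/2<|x|<k/2$. Call it $\gamma_{jk}$.

Let $\gamma'_{jk}\subset A_j$ be the arc with the same endpoints on which $y$ increases by an additional $\varepsilon_{jk}$ as $x$ increases. Let $c_{jk}\subset T_j$ be the union of $\gamma_{jk}\subset\partial U$ and $\gamma'_{jk}\subset\partial U'$. Two such curves on $T_j$ are isotopic if their values of $\varepsilon$ agree. They can be isotoped to meet once if the values differ by one.

**Proposition 3.1.** *If $w$ contains $c_{j1},\dots,c_{jp}$ as a subsequence for every $j$, then $Z(w)$ is a trace.*

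*Proof.* Let $H$ be the union of $U'$ and the $pn$ one-handles given by neighborhoods in $U$ of the arcs $\gamma_{jk}$. The rest of a neighborhood of $D$ is a 2-handle attached to $H$. What remains of $U$ is a ball attached along a sphere with $pn$ holes, which amounts to $pn-1$ further 2-handles.

Taking products with $I$ gives a handle decomposition of $Y\times I$. All the $c_{jk}$ lie in $\partial H$. So it suffices to show that $H\times I$, together with the handles along the $c_{jk}$ and the handle coming from $D$, is a ball.

Choose a height function $\eta:\gamma\to(0,1)$ depending only on $|x|$. Take it constant on each interval of values of $|x|$ swept out by an arc $\gamma_{jk}$, and strictly increasing in $|x|$ elsewhere. Only the order of the curves on each $T_j$ matters for $Z(w)$. Hence we may attach $c_{jk}$ at the level $\eta(\gamma_{jk})$.

In $\partial H$, the attaching circle of the $D$-handle is disjoint from all the $c_{jk}$. We may therefore move it vertically in $\partial H\times I$ until its height is $\eta$.

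The curve $c_{jk}$ runs once over the 1-handle along $\gamma_{jk}$ and misses the other $pn-1$ such handles. Cancel these $pn$ pairs. What is left is $U'\times I\cong S^1\times B^3$ together with the $D$-handle.

The attaching circle of the $D$-handle ran once over each cancelled 1-handle, at the level of the cancelling curve. Cancellation replaces its passage along $\gamma_{jk}$ by $\gamma'_{jk}$. Only one strand is involved each time, so the framing of $c_{jk}$ does not affect the isotopy class of the resulting knot. That knot is

$$x\longmapsto(x,\,y_0(x),\,\eta(x))\in T_0\times I,$$

where $y_0:[-p/2,p/2]\to\mathbb R$ satisfies

$$y_0(k/2)-y_0(-k/2)=\frac{kr}p+\sum_j\sum_{i\le k}\varepsilon_{ji}. \tag{3}$$

Deform $y_0$ linearly to $y_1(x)=r'x/p$, keeping the other two coordinates fixed. For $k=p$, the quantity (3) equals $r'$ by (2), so the curve stays closed.

Two distinct points of the curve have the same height and the same $x$ modulo 1 only when their parameters are $\pm k/2$ with $1\le k\le p-1$. For these $k$, condition (2) says that (3) and $kr'/p$ are non-integers with the same integer part. The difference of the two $y$-coordinates is therefore never an integer during the deformation. So the deformation is an isotopy.

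The final curve projects injectively onto a linear $(p,r')$ curve in $T_0$. Since $ps-qr'=\pm1$, it meets the belt sphere of the remaining 1-handle exactly once. This last pair cancels. ∎

It remains to choose the data so that Corollary 2.3 applies.

**The case $n=1$.** Let $a$ denote the slope with $\varepsilon=0$. Let $b$ denote the slope with $\varepsilon=1$ or $\varepsilon=-1$, whichever occurs (either one, if neither occurs).

| $p$ | $(\varepsilon_{1k})$ | $r,r'$ | $w$ | $w'$ |
|---|---|---|---|---|
| $\le4$ | $0$ | $r=r'$ | $aabaab$ | $w$ |
| $5$ | $\pm(0,0,1,0,0)$ | $\{1,2\}$ | $aabaab$ | $w$ |
| $6$ to $9$ | $0$ | $r=r'$ | $(aaab)^3$ | empty |
| $10$ | $\pm(0,0,0,1,0,0,1,0,0,0)$ | $\{1,3\}$ | $aaabaabaaa\,cc'$ | empty |

In the first and third rows, take any $r'$ with $qr'\equiv1 \pmod p$.

In the second and fourth rows, one of the two listed numbers is congruent to $\pm q^{-1}$ modulo $p$. Take it as $r'$, take the other as $r$, and give $\varepsilon$ the sign of $r'-r$. Then (2) holds, because $\lfloor2k/5\rfloor=0,0,1,1$ for $k=1,\dots,4$, and $\lfloor3k/10\rfloor=0,0,0,1,1,1,2,2,2$ for $k=1,\dots,9$.

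In the first three rows, $ww'$ has trivial monodromy by (1). In the last row, (1) shows that the first ten twists have product $-t_a^4$. Its inverse is

$$-t_a^{-4}=(t_a^{-2}t_bt_a^2)\,t_b.$$

This is a product of two right-handed twists, which supplies the curves $c$ and $c'$.

**The case $n\ge2$.** Divide the boundary tori into pairs and triples. As rows $(\varepsilon_{jk})_k$, use the periodic sequences with periods $001,110$ for a pair, and with periods $001,010,100$ for a triple. All column sums then equal the same number $N$. So (2) holds with $qr'\equiv1\pmod p$ and $r=r'-Np$.

By (1), the first six slopes of each periodic row have monodromy $-1$. If $p\le6$, let $w=w'$ consist of the first six slopes on each torus. If $p\le12$, let $w$ consist of the first twelve and let $w'$ be empty.

In every case Proposition 3.1 and Corollary 2.3 apply. This proves Theorem C. ∎

## 4. Proof of Theorem B

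### 4.1. Good 3-manifolds

A *$d$-grid* on a torus consists of $d$ disjoint parallel essential curves $\mu_1,\dots,\mu_d$ and a curve $\lambda$ meeting each of them once.

Call $Y$ *$d$-good* if it is obtained from a genus $g$ handlebody $H$ by attaching 2-handles, and the following two conditions hold.

1. Each $T_j$ carries a $d$-grid lying in $\partial H$.
2. There are a complete disc system $D_1,\dots,D_g$ of $H$ and grid curves $e_1,\dots,e_g$, with those of type $\mu$ listed first, such that $e_i$ meets $D_i$ once and misses $D_j$ for all $j>i$.

Since $\chi(Y)=0$, there are $g-1$ two-handles. Denote their attaching circles by $\beta_i$ and their cocores by $\tau_i$. Each 2-handle meets $\partial Y$ in two discs, its *feet*.

**Lemma 4.1.** *If a link has a bridge position in which each component has at most $d$ bridges, then its exterior is $d$-good.*

*Proof.* Put the link in plat position and join consecutive minima by tunnels. The exterior $H$ of the link and the tunnels is the exterior of the upper trivial tangle. The meridians at the maxima are dual to the bridge discs; take them as the $e_i$. Complete them to grids that miss the feet. ∎

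The torus link $T(np,nq)$ has a bridge position with $\min(p,q)$ bridges on each of its $n$ components. Its exterior satisfies the hypothesis of Lemma 2.1. Hence $E(n)_{p,q}\cong X(Y)$ with $Y$ $d$-good whenever $\min(p,q)\le d$.

**Lemma 4.2.** *If $b(K)\le dn$, then $E(n)_K\cong X(Y)$ for a $d$-good $Y$.*

*Proof.* Give the exterior $Y_K$ of $K$ the structure in the proof of Lemma 4.1, with handlebody $H_K$. Divide $\partial Y_K$ into meridional annuli $A_1,G_1,\dots,A_n,G_n$, in cyclic order. Arrange that each $A_j$ contains at most $d$ of the $e_i$, and that the $G_j$ miss the $e_i$ and the feet.

Let $Q$ be a $2n$-gon. Form $Y$ by gluing $S^1\times Q$ to the annuli $G_j$ along alternate sides of $Q$. The torus $T_j$ is then the union of $A_j$ and $S^1\times(\text{the }j\text{th free side})$.

We have $Y\cong Y_K\cup(S^1\times R)$, where $R$ is a sphere with $n+1$ holes and $S^1$ is the meridian of $K$. Choose the product structure so that $R$ meets $\partial Y_K$ in a Seifert longitude. Gluing $n$ copies of $M$ fiberwise to $T^2\times R$ gives $E(n)$ minus a fiber neighborhood. Hence $X(Y)\cong E(n)_K$.

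Choose $n-1$ disjoint arcs in $Q$, the $j$th joining free side $j$ to free side $n$. They cut $Q$ into collars of the glued sides. So $Y$ is obtained from $Y_K$ by attaching $n-1$ pieces of the form $S^1\times(\text{band})$. Splitting $S^1$ into a short arc and its complement splits each piece into a 1-handle and a 2-handle. Let $H$ be $H_K$ together with these 1-handles.

The grid on $T_j$ consists of $d$ meridians in $A_j$, including the $e_i$ there, and a curve $\lambda_j$. This curve crosses $A_j$, avoiding the feet, and returns along free side $j$ at a point of the short arc.

For $j<n$, the curve $\lambda_j$ meets the cocore of the $j$th new 1-handle once and misses the other new cocores. The $e_i$ miss all the new cocores. Append $\lambda_1,\dots,\lambda_{n-1}$ to the list of curves, and append these cocores to the disc system. ∎

**Lemma 4.3.** *Attaching 2-handles to $H\times I$ along $e_1,\dots,e_g$, at distinct levels and with any framings, gives $B^4$.*

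*Proof.* The belt sphere $\partial(D_g\times I)$ meets $e_g$ once and meets no other $e_i$. Cancel this pair and use induction. ∎

Suppose $Y$ is 4-good. Take $w=w'$ to be $\mu_1\mu_2\lambda\mu_3\mu_4\lambda$ on each torus. Then $ww'$ has trivial monodromy by (1), and both halves are traces by Lemma 4.3. Corollary 2.3 and Lemma 4.2 now give Theorem B(2).

### 4.2. Core systems

A *core system* of a handlebody $V$ is a link consisting of the cores of the summands in some decomposition of $V$ as a boundary sum of solid tori. We need three elementary facts.

**Lemma 4.4.** *Let $c\subset\partial V$ be a simple closed curve meeting a properly embedded disc $\delta$ once. Let $C$ be a core system of $V$ cut along $\delta$. Then $C$, together with $c$ pushed slightly inward, is a core system of $V$.*

*Proof.* A neighborhood of $c\cup\delta$ is a solid torus with core $c$, split off from $V$ by a disc. The rest is isotopic, keeping $C$ fixed, to $V$ cut along $\delta$. ∎

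By induction, $e_1,\dots,e_g$ form a core system of $H$ when they are pushed inward to decreasing depths.

**Lemma 4.5.** *Let $S^3=H_0\cup(\Sigma\times I)\cup H_1$ be a Heegaard splitting, and let $C$ be a core system of $H_0$. Let $\Lambda'\subset\Sigma\times I$ be a link each of whose components has one maximum and one minimum. Then $C\cup\Lambda'$ is a core system of one side of a Heegaard splitting of $S^3$.*

*Proof.* Pull the maxima up and the minima down, so that the middle level cuts $\Lambda'$ into two trivial tangles. Let $V$ be the part below that level, together with neighborhoods of the upper arcs. Both $V$ and its complement are handlebodies.

The lower arcs have disjoint bridge discs that miss $H_0$. A neighborhood of one such disc and the corresponding upper arc is a solid torus whose core is that component of $\Lambda'$. The handlebody $V$ is the boundary sum of these solid tori and a copy of $H_0$. ∎

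**Lemma 4.6** (compare [GK]). *Let $X$ be built from a ball $B$, 2-handles along an $m$-component link $\Lambda$, and a ball $B'$. Suppose that $\partial B=V\cup V'$ is a Heegaard splitting and that $\Lambda$ is a core system of $V$. Then $X$ has an $(m,0)$-trisection whose handlebodies are $V$, $V'$ and the result $V_\Lambda$ of surgery on $\Lambda\subset V$.*

*Proof.* Attach a collar $V\times I$ to $B$, and attach the 2-handles to its outer face. They cancel the 1-handles of $V\times I$. So the collar and the 2-handles form a ball with boundary $V\cup V_\Lambda$. Surgery on a core system yields a handlebody. This ball, $B$ and $B'$ are the three sectors. ∎

### 4.3. The trisection

The next proposition proves Theorem B(1).

**Proposition 4.7.** *If $Y$ is 3-good, then $X(Y)$ has a $(12n-2,0)$-trisection.*

*Proof.* Put $\Sigma=\partial H$, and let $P\subset\Sigma\cap T$ be a regular neighborhood of the grids.

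*Step 1: the word.* List all the $\mu$-curves and then all the $\lambda$-curves. The cube of this word has trivial monodromy by (1). Use Hurwitz moves to bring $e_1,\dots,e_g$ to the front, changing only the other curves. This gives a word $u$ of length $4n$, lying in $P$, with the same monodromy. Apply Lemma 2.2 with $w=uu$ and $w'=u$.

*Step 2: the upper ball.* In $Z(w')$, let $B'$ be $H\times I$ together with the handles along the $e_i$. It is a ball by Lemma 4.3. Turn $Z(w')$ upside down. Then $X(Y)$ is obtained from $Z(w)$ by attaching 2-handles along the $\psi$-images of the belt circles of the other 2-handles of $Z(w')$, and then attaching $B'$. These circles are of two kinds.

The first kind consists of the belt circles of $4n-g$ Lefschetz handles. The framing of such a handle differs from the surface framing by one, so its belt circle is isotopic to a surface-parallel copy of its vanishing cycle. The images under $\psi$ are level curves in $P\times I$, lying above the curves of $w$ and below $J$.

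The second kind consists of the $g-1$ circles $\beta_i^*=\psi(\partial(\tau_i\times I))$. Before applying $\psi$, isotope $\tau_i$ sideways out of its 2-handle, staying away from $P$. The result is a boundary-parallel arc $\tau_i'$ in a thin collar of $\Sigma$ in $H$. Now $\beta_i^*$ consists of $\tau_i'\times0$, $\tau_i'\times1$ and two strands in $C(w)$.

These strands are vertical below $J$ and monotone over $J$. A level-preserving perturbation over $J$ makes them miss the centers of the feet, and we then push them radially off the feet. Thus $\beta_i^*$ lies in

$$\partial(H\times I)=H_0\cup(\Sigma\times I)\cup H_1,\qquad H_i=H\times i.$$

Extend the height function over the thin collars in $H_0$ and $H_1$. Then $\beta_i^*$ has one minimum and one maximum.

*Step 3: the lower ball.* In $Z(w)$, let $B$ be $H\times I$ together with the handles along the $e_i$ of the **second** copy of $u$. It is a ball by Lemma 4.3.

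These surgeries only reglue $\Sigma\times I$ along levels by Dehn twists supported in $P$. So $\partial B=S^3$ still consists of $H_0$, $H_1$ and a $\Sigma$-bundle over $I$. The height function on the other attaching circles is unchanged.

The remaining 2-handles are attached along a link $\Lambda\subset\partial B$. It consists of:

* the curves $e_1,\dots,e_g$ of the **first** copy of $u$;
* $12n-3g$ further level curves;
* the $g-1$ level curves $\beta_i$;
* the $g-1$ curves $\beta_i^*$.

So $\Lambda$ has $12n-2$ components, and $X(Y)=B\cup(\text{2-handles along }\Lambda)\cup B'$.

*Step 4: the core system.* The first copies of the $e_i$ occupy the lowest levels of $w$. At and below these levels, the curves $\beta_i$ and $\beta_i^*$ stay away from $P$. We can therefore push these $e_i$ down into $H_0$, past the thin collar, keeping their order. There they form a core system, by the remark after Lemma 4.4.

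Tilt every other level curve so that it has one maximum and one minimum. Lemmas 4.5 and 4.6 finish the proof. ∎

## 5. Proof of Theorem A

**Proposition 5.1.** *For every two-bridge knot $K$, there is a surface $F_K\subset S^4$ with an $(11;1,1,1)$-bridge trisection whose double branched cover is $E(1)_K$.*

*Proof.* Let $Y$ be the exterior of $K$, so that $X(Y)=E(1)_K$. Give $Y$ the 3-good structure of Lemma 4.1. Then $g=2$ and there is a single 2-handle, with attaching circle $\beta$ and cocore $\tau$. Its feet lie at the two minima of $K$, hence in different complementary discs of the grid.

*Step 1: the link.* The star relation [Ge] says that $(t_{\mu_1}t_{\mu_2}t_{\mu_3}t_\lambda)^3$ is the product of the three boundary twists of $P$. So the isotopy used to define $\psi$ can be chosen to fix the two endpoints of $\tau$.

With this choice, $\psi(\partial(\tau\times I))$ is the belt circle of the $\beta$-handle of $Z(w)$. Hence $\beta^*$ is a meridian of $\beta$. Since $\beta$ misses $P$, we may place it above all the other level curves.

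The ten-component link $\Lambda$ of Proposition 4.7 now has a simple description in a genus two splitting $S^3=H_0\cup(\Sigma\times I)\cup H_1$. It consists of nine curves at distinct levels and a meridian of the highest one, $\beta$. The lowest two curves form a core system of the handlebody bounded by a level just above them.

All nine level curves are nonseparating in $\Sigma$. For $\beta$ this holds because $\partial Y$ is connected. The others are images of grid curves under diffeomorphisms of $\Sigma$, and every grid curve meets another one exactly once.

*Step 2: the involution.* Let $\sigma$ be the hyperelliptic involution of $\Sigma$. Since $\Sigma$ has genus two, $\sigma$ extends to an involution of any handlebody bounded by $\Sigma$. So $\sigma\times\mathrm{id}$ extends to an involution $\iota$ of $S^3$.

Every nonseparating curve on $\Sigma$ is isotopic to a $\sigma$-invariant curve through exactly two fixed points [HS]. Isotope each of the nine curves, within its own level, to such a position.

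*Step 3: an invariant core system.* Start with the invariant genus two handlebody $V$ that has the lowest two curves as a core system. Add the other level curves in order of height, as follows.

Extend $V$ vertically until the next curve $c$ lies just inside its boundary. At a fixed point on $c$, drill out a short invariant arc that passes under $c$ and has its ends on $\partial V$, one on each side of $c$. Choose the ends off the projections of all higher curves, so that later vertical extensions are not obstructed.

This stabilizes the Heegaard splitting equivariantly. The small invariant disc $\delta$ cut off by the arc meets $c$ once and misses the earlier curves. Cutting along $\delta$ recovers the previous handlebody up to isotopy. By Lemma 4.4, $c$ and the earlier curves form a core system of the new $V$.

After the step for $\beta$, the curve $\partial\delta\subset\partial V$ is an invariant meridian of $\beta$ with two fixed points. Use it as $\beta^*$: push it slightly inward and drill once more.

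There are eight steps in all. Each raises the genus by one and adds two fixed points to $\partial V$. We obtain an invariant genus ten splitting $S^3=V\cup V'$ in which $\Lambda$ is a core system of $V$. The involution has 22 fixed points on $\partial V$, so it is hyperelliptic there.

*Step 4: the quotient.* The involution $\iota$ reverses each component of $\Lambda$ and acts as the elliptic involution on the boundary of its neighborhood. It therefore extends over any Dehn filling (the Montesinos trick). So the hyperelliptic involution of $\partial V$ extends over all three handlebodies $V$, $V'$, $V_\Lambda$ of the trisection given by Lemma 4.6.

An involution of a handlebody that is hyperelliptic on the boundary is conjugate to the standard one [PP]. Hence the three quotients are balls, and the three branch sets are trivial 11-string tangles with common endpoints.

The union of any two of these tangles is a link in $S^3$ whose double branched cover is the boundary of a sector, namely $S^3$. By Waldhausen's theorem [W], this link is the unknot.

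Capping off the three unknots with trivial discs gives a surface $F_K\subset S^4$ with an $(11;1,1,1)$-bridge trisection [MZ, §2]. Its double branched cover has a trisection with spine $V\cup V'\cup V_\Lambda$. A spine determines the 4-manifold [GK], so this cover is $E(1)_K$. ∎

*Proof of Theorem A.* For odd $q\ge3$, let $K$ be the $(2,q)$-torus knot. By Lemma 2.1, $E(1)_K\cong E(1)_{2,q}$.

Let $F_q$ be the connected sum of $F_K$ with $h-10$ copies of the unknotted projective plane whose double branched cover is $\overline{\mathbb{CP}}{}^2$. That plane has a $(2;1,1,1)$-bridge trisection. So $F_q$ has an $(h+1;1,1,1)$-bridge trisection [MZ], and its double branched cover is

$$X_q=E(1)_{2,q}\,\#\,(h-10)\overline{\mathbb{CP}}{}^2 .$$

The bridge trisection shows that $F_q$ is connected and has Euler characteristic $2-h$. It also gives a presentation of $F_q$ with one minimum, $h$ saddles and one maximum [MZ, §3].

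The normal Euler number $e$ of $F_q$ is $-2$ times the signature of $X_q$, so $|e|=2h-4\ne0$. Hence $F_q$ is nonorientable of genus $h$. Its knot group is generated by one meridian, so it is $\mathbb Z/2$. A nonorientable surface with this group and with $|e|\ne2h$ is topologically unknotted [COP].

The plurigenera of algebraic surfaces are diffeomorphism invariants [FM]. The $m$th plurigenus of $X_q$ grows like $m(\frac12-\frac1q)$. So the $X_q$ are pairwise non-diffeomorphic, and none is diffeomorphic to a rational surface.

The unknotted surface with the same genus and Euler number as $F_q$ has double branched cover $\mathbb{CP}^2\#(h-1)\overline{\mathbb{CP}}{}^2$, which is rational. Therefore the surfaces $F_q$ are smoothly knotted and pairwise inequivalent. ∎

## References

[A1] S. Akbulut, *The Dolgachev surface. Disproving the Harer–Kas–Kirby conjecture*, Comment. Math. Helv. 87 (2012).

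[A2] S. Akbulut, *An infinite family of exotic Dolgachev surfaces without 1- and 3-handles*, J. Gökova Geom. Topol. 3 (2009).

[B] R. İ. Baykur, *On four-manifolds without 1- and 3-handles*, Proc. Amer. Math. Soc. 153 (2025).

[BS] R. İ. Baykur and O. Saeki, *Simplifying indefinite fibrations on 4-manifolds*, arXiv:1705.11169.

[BlS] S. Bleiler and M. Scharlemann, *A projective plane in $\mathbb R^4$ with three critical points is standard. Strongly invertible knots have property P*, Topology 27 (1988).

[COP] A. Conway, P. Orson and M. Powell, *Unknotting nonorientable surfaces*, arXiv:2306.12305.

[FKV] S. Finashin, M. Kreck and O. Viro, *Non-diffeomorphic but homeomorphic knottings of surfaces in the 4-sphere*, Lecture Notes in Math. 1346 (1988).

[FS] R. Fintushel and R. Stern, *Knots, links, and 4-manifolds*, Invent. Math. 134 (1998).

[FM] R. Friedman and J. Morgan, *Algebraic surfaces and Seiberg–Witten invariants*, J. Algebraic Geom. 6 (1997).

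[GK] D. Gay and R. Kirby, *Trisecting 4-manifolds*, Geom. Topol. 20 (2016).

[Ge] S. Gervais, *A finite presentation of the mapping class group of a punctured surface*, Topology 40 (2001).

[G] R. Gompf, *Nuclei of elliptic surfaces*, Topology 30 (1991).

[GS] R. Gompf and A. Stipsicz, *4-Manifolds and Kirby Calculus*, Amer. Math. Soc., 1999.

[HS] A. Haas and P. Susskind, *The geometry of the hyperelliptic involution in genus two*, Proc. Amer. Math. Soc. 105 (1989).

[Ki] R. Kirby, *Problems in low-dimensional topology*, in Geometric Topology, AMS/IP, 1997.

[Ku] D. Kusuda, *On elliptic surfaces which have no 1-handles*, arXiv:2410.16900.

[LM] P. Lambert-Cole and J. Meier, *Bridge trisections in rational surfaces*, arXiv:1810.10450.

[LY] J. A Lee and K.-H. Yun, *Knot surgery 4-manifolds $E(n)_K$ without 1- and 3-handles*, arXiv:2601.11211.

[MZ] J. Meier and A. Zupan, *Bridge trisections of knotted surfaces in $S^4$*, Trans. Amer. Math. Soc. 369 (2017).

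[MY] N. Monden and R. Yabuguchi, *Knot surgered elliptic surfaces without 1- and 3-handles for a $(2,2h+1)$-torus knot*, arXiv:2503.06102.

[PP] A. Pantaleoni and R. Piergallini, *Involutions of 3-dimensional handlebodies*, Rend. Istit. Mat. Univ. Trieste 43 (2011).

[T] M. Tange, *Exotic elliptic surfaces without 1-handles*, arXiv:2501.03935.

[W] F. Waldhausen, *Über Involutionen der 3-Sphäre*, Topology 8 (1969).

[Y] K. Yasui, *Elliptic surfaces without 1-handles*, J. Topol. 1 (2008).
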